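\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\CN}{\mathsf{CN}}\newcommand{\bE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}\newcommand{\ev}{\mathrm{ev}}\newcommand{\coev}{\mathrm{coev}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\hf}[2]{\{#1,#2\}}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Inv}{Inv}
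\DeclareMathOperator{\sign}{sign}

\title[The local field theory of a conformal net]{The local field theory of a conformal net is Reshetikhin--Turaev theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conformal net of finite index is a fully dualizable object of the $3$-category of conformal nets, so the cobordism hypothesis associates to it a local three-dimensional topological field theory. Bartels, Douglas, and Henriques asked which manifold invariants arise in this way, and predicted that loop group nets give the Reshetikhin--Turaev invariants. We prove this for every completely rational net with positive energy. The theory extends to oriented manifolds with $p_1$-structure, its once-extended part is the Reshetikhin--Turaev theory of the representation category of the net, and its framing anomaly is exactly $e^{2\pi i c/24}$, where $c$ is the central charge. In particular, a loop group net is a value on the point for Chern--Simons theory.
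\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background and results}
Conformal nets describe chiral conformal field theories by means of von Neumann algebras attached to intervals. Bartels, Douglas, and Henriques assembled the nets of finite index into a symmetric monoidal $3$-category~\cite{I,III,IV}, and proved that each such net is fully dualizable~\cite{V}. One aim of that programme~\cite{BDH09} was to construct three-dimensional field theories that are local down to points, with Chern--Simons theory as the main example.

The introduction of~\cite{V} leaves two things open. First, the $3$-category must be presented as a symmetric monoidal $(\infty,3)$-category before the cobordism hypothesis can be applied to it. Second, the resulting framed field theory $Z_\cA$ of a net $\cA$ must be identified. For loop group nets, its invariants were predicted to be those of Witten and Reshetikhin--Turaev~\cite{Wit,RT}. The first point is a matter of coherence, and we deal with it in Proposition~\ref{prop:model}. The main subject of this paper is the second.

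Call a net \emph{rational} if it is an irreducible, diffeomorphism covariant, positive-energy net of finite index. Its finite-index sectors form a unitary modular category $\Rep(\cA)$, with dimensions $d_a$ and twists $\theta_a=e^{2\pi i h_a}$, where $h_a$ is the lowest energy of the simple sector $a$. For a framed link $L\subset S^3$, let $\langle L\rangle$ be its ribbon invariant with every component colored by $\sum_a d_a\,a$. Let $W_L$ be the $4$-manifold obtained by attaching $2$-handles to the $4$-ball along $L$. A framing $f$ of $\partial W_L$ determines a relative Pontryagin number $p_1(W_L,f)\in\Z$.

\begin{theorem}\label{thm:invariant}
Let $\cA$ be a rational net of central charge $c$, and put $D:=e^{-2\pi i c/8}\sum_a d_a^2\theta_a$. Then $D^2=\sum_a d_a^2$. If $M=\partial W_L$ for an $m$-component link $L$, then for every framing $f$ of $M$ compatible with its orientation,
\[
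Z_\cA(M,f)\;=\;e^{-2\pi i c\,p_1(W_L,f)/24}\;D^{-1-m}\,\langle L\rangle .
\]
\end{theorem}

Equivalently, $Z_\cA(M,f)$ is the Reshetikhin--Turaev invariant of $M$ for $\Rep(\cA)$ and $D$, multiplied by the framing factor $\exp\bigl(\tfrac{2\pi i c}{24}(3\sign W_L-p_1(W_L,f))\bigr)$. The formula involves one overall orientation convention, which is fixed in Section~\ref{sec:circle}.

The net of a compact, simple, simply connected group $G$ at level $k\ge1$ is rational, and its representation category is the modular category of integrable level $k$ modules~\cite{Ten,Gui}. For that category $D$ is positive~\cite[\S3.3]{BK}. This gives the prediction of~\cite{V}.

\begin{corollary*}
The local field theory of the loop group net of $G$ at level $k$ computes the Witten--Reshetikhin--Turaev invariants of $G$ at level $k$, with the framing dependence prescribed by $c=k\dim G/(k+h^\vee)$.
\end{corollary*}

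Theorem~\ref{thm:invariant} follows from a statement about the whole theory. A modular category has six once-extended Reshetikhin--Turaev theories on oriented manifolds with $p_1$-structure. They correspond to the sixth roots of $p_+/p_-$, where $p_\pm=\sum_a d_a^2\theta_a^{\pm1}$.

\begin{theorem}\label{thm:extended}
For a rational net $\cA$, the theory $Z_\cA$ extends to a local field theory of oriented manifolds with $p_1$-structure. The restriction of this extension to dimensions $1$, $2$, and $3$ is the Reshetikhin--Turaev theory of the modular category $\Rep(\cA)$ with the sixth root $e^{2\pi i c/24}$.
\end{theorem}

The sixth root cannot be read off from $\Rep(\cA)$. For example, the $E_8$ net has trivial representation category, and Theorem~\ref{thm:invariant} gives it the nontrivial invariant $e^{-2\pi i p_1(W_L,f)/3}$. The root is determined by the following result, which compares a purely categorical circle action with the Hamiltonian of the net.

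\begin{theorem}\label{thm:rotation}
For a rational net $\cA$, the category that $Z_\cA$ assigns to the circle with its rotation-invariant framing is equivalent to $\Rep(\cA)$, in such a way that the full rotation of the circle acts as $e^{2\pi i(L_0-c/24)}$.
\end{theorem}

We use the cobordism hypothesis~\cite{Lur} as a quoted theorem, since it is what defines $Z_\cA$. We do not treat coordinate-free nets without positive energy. We also do not prove that $D>0$ for every rational net. That is the assertion that $c$ agrees modulo $8$ with the central charge of $\Rep(\cA)$; the agreement modulo $4$, which Theorem~\ref{thm:invariant} recovers, is due to Kac, Longo, and Xu~\cite{KLX}.

The algebras and Hilbert spaces that a net assigns to circles and surfaces were constructed, projectively, in~\cite{II}. Henriques~\cite{Hen} proposed a related value on the point for Chern--Simons theory. Freed, Scheimbauer, and Teleman~\cite{FST} recently constructed an algebraic $3$-category in which every Reshetikhin--Turaev theory has a point generator. There the choice among the six theories is part of the input, whereas here it is computed from the net. Their treatment of $p_1$-structures, which builds on~\cite{DSPS}, is the model for our Section~\ref{sec:p1}. The use of cyclic permutations to detect a central charge goes back to work on permutation orbifolds~\cite{LX,KLX,Bis}, and it also underlies Sopenko's index for invertible lattice phases~\cite{Sop}.

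\subsection*{Overview}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:cat} we construct the $(\infty,3)$-category and make two computations in it. The Serre automorphism of a net is trivial, and the braiding on the endomorphisms of an identity defect is the Doplicher--Haag--Roberts braiding.

In Section~\ref{sec:p1} we extend $Z_\cA$ to manifolds with $p_1$-structure. The one serious obstruction is an invertible sector, which we show to be transparent and hence trivial. The classification of once-extended theories then identifies $Z_\cA$ up to a sixth root $\kappa$.

In Section~\ref{sec:anomaly} we compute $\kappa$. The categorical trace of a cyclic permutation of $\cA^{\otimes n}$ is the value of $Z_\cA$ on an $n$-fold cover of the circle. The defect between $\cA^{\otimes n}$ and its cyclic orbifold maps this trace, equivariantly for rotations, to the circle category of the orbifold. The known spins of twisted sectors then show that the ratio of $\kappa$ and $e^{2\pi ic/24}$ has order dividing $n^2-1$. The cases $n=2$ and $n=3$ finish the proof.

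The results that we quote are stated in Appendix~\ref{app}, with labels [Q1]--[Q8].

\setcounter{section}{-1}
\section{Nets, sectors, and twists}\label{sec:prelim}

\subsection*{Nets and sectors}
We use the definitions of~\cite{IV}, and its labels [1-x], [2-x], [3-x] for data and axioms. Thus $\CN_0$, $\CN_1$, and $\CN_2$ are the symmetric monoidal categories of nets, defects, and sectors. A rational net is regarded as a coordinate-free net as in~\cite[\S4]{I}. We exclude the trivial net, for which there is nothing to prove, so the local algebras are type III factors.

The standard circle is $S=\R/6\Z$, with upper half $[0,3]$ and defect points $\pm1.5$. A sector from $\id_\cA$ to itself is a representation of $\cA$ on $S$, and $H_0$ denotes the vacuum sector. We write $H\boxtimes K$ for vertical fusion, with $H$ on top. We write $H*K$ for horizontal fusion, which glues the interval $[2,4]$ of $H$ to the interval $[-1,1]$ of $K$. The boundary of $H*K$ is $\R/8\Z$. Let $\Phi\colon\R/8\Z\to S$ be the diffeomorphism used in the left identity [1-7]. It carries the interval $[-1,1]$ of $H$ and the interval $[2,4]$ of $K$ identically to the intervals of $S$ with the same names.

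For an interval $I\subset S$ with complement $I'$, let $H(I)$ be the space of bounded $\cA(I')$-linear maps $H_0\to H$. If $H\neq0$ it contains a unitary $\xi$, and then $H(I)=\xi\cA(I)$ by Haag duality.

\subsection*{Twists}
The following lemma will remove several ambiguities in our identifications of categories.

\begin{lemma}\label{lem:twist}
Let $\cD$ be a fusion subcategory of a modular category $\cB$, let $\gamma\in\cB$ be simple, and let $z\in\C^\times$. Suppose that, for every simple $a\in\cD$, all simple summands of $a\otimes\gamma$ have twist $z\theta_a$. Then $z=\theta_\gamma$, and $\gamma$ centralizes $\cD$. If $\cD=\cB$, then $\gamma\cong1$ and $z=1$.
\end{lemma}

\begin{proof}
The case $a=1$ gives $z=\theta_\gamma$. The double braiding of $a$ and $\gamma$ is $\theta_{a\otimes\gamma}\theta_a^{-1}\theta_\gamma^{-1}$, so it is the identity. The last assertion is modularity.
\end{proof}

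\section{The $(\infty,3)$-category of conformal nets}\label{sec:cat}

\subsection{Construction}

\begin{proposition}\label{prop:model}
There is a symmetric monoidal $(\infty,3)$-category $\cC$ with the following properties.
\begin{enumerate}
\item[(a)] There is an essentially surjective symmetric monoidal map from $\CN_0$ to the space of objects of $\cC$. It is covered by a map from $\CN_1$ to the space of $1$-morphisms.
\item[(b)] For nets $\cA$ and $\cA'$, the $(\infty,2)$-category $\cC(\cA,\cA')$ is the bicategory of defects, sectors, and intertwiners. Composition, its associator, the interchange isomorphism, and the tensor product are those of~\cite{IV}, and $\id_\cA$ is the identity of $\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first ignore identity defects. By [3-1]--[3-4], vertical fusion makes $\CN_2\rightrightarrows\CN_1$ a symmetric monoidal pseudo double category $\bE$ lying over $\CN_0\times\CN_0$. Call sectors its loose arrows, and isomorphisms of defects its tight arrows.

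By [3-5] and [3-7], the whiskers are pseudofunctors in each variable. By [3-6] and [3-8], the switch [2-8] is an interchange law between them. The usual construction of a pseudofunctor of two variables from such data~\cite{GPS,DH} gives a pseudofunctor
\[
\bE\times_{\CN_0}\bE\to\bE,\qquad (H,K)\mapsto (H*H_0)\boxtimes(H_0*K).
\]
By [3-9]--[3-14], the isomorphisms [2-9]--[2-12] form an invertible tight transformation between the two triple composites. By [3-15]--[3-17], it satisfies the pentagon identity. Mac Lane's coherence theorem therefore makes $[n]\mapsto\bE\times_{\CN_0}\dots\times_{\CN_0}\bE$ a semisimplicial object in the $(2,1)$-category of symmetric monoidal pseudo double categories. The source and target functors are fibrations~\cite[\S0]{IV}, so these strict fiber products are homotopy fiber products.

The nerve of a pseudo double category whose tight arrows are invertible is a $2$-fold Segal space, and we complete it to an $(\infty,2)$-category. Completion preserves finite products, and over a space it is computed fiberwise. It therefore preserves the fiber products above. We obtain a commutative monoid among non-unital category objects in $(\infty,2)$-categories, with space of objects $\CN_0$. By the fibration property, the fiber of its object of morphisms over $(\cA,\cA')$ is the bicategory in (b).

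Next we restore the identities. The left identity [1-7] and its pass [2-13], subject to [3-18] and [3-19], define a pseudofunctor $\bE\times[1]\to\bE$ over $\CN_0\times\CN_0$, where $[1]$ is a single loose arrow. This gives a natural transformation from left composition with identity defects to the identity functor. Its components are invertible sectors, so it is an equivalence after completion. The same holds on the right, so $\cA\mapsto\id_\cA$ is a quasi-unit in the sense of [Q3]. Tensor products of identity defects are identity defects, so the structure maps of the commutative monoid preserve quasi-units.

By [Q3] we obtain a commutative monoid in $3$-fold Segal spaces. Let $\cC$ be its completion. Completion preserves finite products and morphism objects, so (a) and (b) hold.
\end{proof}

By (a), an automorphism $g$ of a net defines an invertible $1$-morphism of $\cC$. It is the identity defect with one of its two colors twisted by $g$, and we denote it by $g$ as well.

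\subsection{Duals}
Let $\cC^\fin\subset\cC$ consist of the finite nets, defects, and sectors of~\cite{V}. Duals and adjoints are detected in homotopy $2$-categories, so $\cC^\fin$ has all duals by [Q2]. From now on we work in $\cC^\fin$. By [Q1], every net $\cA$ determines a framed theory $Z_\cA$.

The endomorphisms of the unit object are finite sums of type I factors. The functor $R\mapsto\Hom(1,R)$ sends them, symmetric monoidally, to finite semisimple categories. We apply this functor whenever we speak of the category assigned to a circle.

\begin{lemma}\label{lem:serre}
The Serre automorphism of $\cA$ is equivalent to the identity.
\end{lemma}

\begin{proof}
The Serre automorphism measures the difference between the right adjoint of $\ev$ and the composite of $\coev$ with the symmetry. By [Q2], the adjoint of a defect is obtained by exchanging the two colors. Both $\ev$ and $\coev$ evaluate $\cA$ on a folded interval, and exchanging the colors turns one formula into the other, with the tensor factors transposed. So the two $1$-morphisms agree.
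\end{proof}

\subsection{The braiding}
Let $\cA$ be rational. As a monoidal category, $\End(\id_\cA)$ is $\Rep(\cA)$ with Connes fusion. It also has a braiding from the Eckmann--Hilton argument.

\begin{proposition}\label{prop:braiding}
This braiding is one of the two Doplicher--Haag--Roberts braidings, and which one does not depend on $\cA$.
\end{proposition}

\begin{proof}
We recall the definition. An equivalence $\id_\cA\circ\id_\cA\simeq\id_\cA$ transports $H*K$ to a sector $\hf HK$ on $S$. Choose natural isomorphisms $p_H\colon\hf H{H_0}\to H$ and $q_K\colon\hf{H_0}K\to K$, and let
\[
\hf H{H_0}\boxtimes\hf{H_0}K\xrightarrow{\ h\ }\hf HK\xleftarrow{\ h'\ }\hf{H_0}K\boxtimes\hf H{H_0}
\]
be the two half-switches of [2-8]. The braiding is
\[
\beta=(q_K\boxtimes p_H)\,h'^{-1}h\,(p_H\boxtimes q_K)^{-1}.
\]
By naturality it does not depend on $p$ and $q$. A change of the equivalence conjugates the transport functor by an invertible object. That conjugation is monoidally isomorphic to the identity, so it does not change $\beta$ either. We use the left identity [1-7], so that $\hf HK$ is $H*K$ reparametrized by $\Phi$.

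Fix a unitary isomorphism of sectors $\omega\colon\hf{H_0}{H_0}\to H_0$. For $x\in\cA([-1,1])$ and $y\in\cA([2,4])$ we have $\omega\hf xy=xy\,\omega$. Hence there are unique maps $p_H$ and $q_K$ with
\begin{equation}\label{eq:pq}
p_H\hf\xi1=\xi\omega\quad(\xi\in H([-1,1])),\qquad q_K\hf1\eta=\eta\omega\quad(\eta\in K([2,4])).
\end{equation}
Indeed, $p_H=\xi\omega\hf{\xi}{1}^*$ for any unitary $\xi$. This formula shows that $p_H$ is $\cA([1,5])$-linear. It is $\cA([-1,1])$-linear, and natural in $H$, because $H([-1,1])$ is stable under composition with that algebra and with intertwiners. By strong additivity, $p_H$ is a morphism of sectors. The same argument applies to $q_K$.

By its construction in~\cite{IV}, the half-switch $h$ is natural for maps that fail to be linear only near the upper defect point of $H$ and the lower defect point of $K$. Writing $h_0$ for its value on vacuum sectors, this says that
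\begin{equation}\label{eq:h}
h\circ(\hf\xi1\boxtimes\hf1\eta)=\hf\xi\eta\circ h_0
\end{equation}
for $\xi\in H([1,2])$ and $\eta\in K([4,5])$. As $h_0$ is a morphism of sectors, we may multiply $\xi$ on the right by $\cA([0,2])$ and $\eta$ by $\cA([3,5])$. So \eqref{eq:h} holds for all $\xi\in H([0,2])$ and $\eta\in K([3,5])$. The reflected statement holds for $h'$.

Now choose unitaries
\[
\xi\in H([0,1]),\quad \xi'\in H([-1,0]),\quad \eta\in K([3,4]),\quad \eta'\in K([2,3]),
\]
and put $u=\xi^*\xi'\in\cA([-1,1])$ and $v=\eta^*\eta'\in\cA([2,4])$. Identify $H_0\boxtimes H_0$ with $H_0$. Since $H_0$ is irreducible, \eqref{eq:pq} and \eqref{eq:h} give scalars $\lambda,\lambda'$, independent of $H$ and $K$, with
\begin{align*}
h(p_H\boxtimes q_K)^{-1}(\xi\boxtimes\eta)&=\lambda\,\hf\xi\eta\,\omega^{-1},\\
h'(q_K\boxtimes p_H)^{-1}(\eta'\boxtimes\xi')&=\lambda'\hf{\xi'}{\eta'}\,\omega^{-1}=\lambda'\hf\xi\eta\,\omega^{-1}uv .
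\end{align*}
The braiding of the unit with itself is the identity, so $\lambda=\lambda'$. Therefore
\begin{equation}\label{eq:beta}
\beta\circ(\xi\boxtimes\eta)\circ uv=\eta'\boxtimes\xi'.
\end{equation}

Use $\xi$ and $\eta'$ to identify $H$ and $K$ with $H_0$, twisted by endomorphisms localized in $[0,1]$ and $[2,3]$. Both $H\boxtimes K$ and $K\boxtimes H$ become $H_0$, twisted by the product of these commuting endomorphisms. The maps $\xi\boxtimes\eta$ and $\eta'\boxtimes\xi'$ become $v^*$ and $u$. Since $u$ and $v$ commute, \eqref{eq:beta} says that $\beta$ is the identity. This is the defining property of a Doplicher--Haag--Roberts braiding.
\end{proof}

\section{Extension to manifolds with $p_1$-structure}\label{sec:p1}

Throughout this section $\cA$ is a rational net.

\subsection{The bounding circle}\label{sec:circle}
In the framed bordism category, $S^1_b:=\coev^R\circ\coev$ is the boundary of the framed disc. Adjunction gives equivalences
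\begin{equation}\label{eq:center}
\Hom(1,Z_\cA(S^1_b))\simeq\End(\coev)\simeq\End(\id_\cA).
\end{equation}
The composite inserts an object into a square with one hole, viewed as a $2$-morphism $S^1_b\otimes\id\Rightarrow\id$. Both compositions of $2$-morphisms are given by juxtaposing squares. So \eqref{eq:center} carries the operation of a disc with several holes to the corresponding iterated product, naturally in the positions of the holes. In particular it is braided, for the product given by the pair of pants. This identification is standard; compare~\cite{FT}.

By Proposition~\ref{prop:braiding}, the category of $S^1_b$ is thus $\Rep(\cA)$, with one of its two braidings. The choice is exchanged if we reverse the rule by which a framing orients a manifold. We fix that rule, once for all nets, so that the braiding is the one whose twist is $e^{2\pi iL_0}$.

\subsection{Twists from two-spheres}
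Let $\cX$ be the component of $\cA$ in the space of objects of $\cC^\fin$. Then $\pi_2\cX$ is the group $\Inv$ of invertible objects of $\Rep(\cA)$, we have $\pi_3\cX=\C^\times$, and the higher homotopy groups vanish. By [Q1], the group $SO(3)$ acts on $\cX$. Let
\[
\cW:=\cX_{hSO(3)}\longrightarrow BSO(3).
\]
Again by [Q1], the inclusion of $\cX$ defines a theory on manifolds whose stabilized tangent bundle has its classifying map lifted to $\cW$. Its restriction to the base point of $\cW$ is $Z_\cA$.

The boundary map $\pi_2BSO(3)\to\pi_1\cX$ sends the generator to the Serre automorphism. By Lemma~\ref{lem:serre}, and because $\pi_3BSO(3)=0$, there is an exact sequence
\[
0\to\Inv\to\pi_2\cW\to\Z/2\to0 .
\]
Call $w\in\pi_2\cW$ \emph{odd} if its image is nonzero. Let $\cW_2:=\cW\times_{BSO(3)}BSO(2)$. Then $\pi_2\cW_2$ consists of the pairs $(w,k)\in\pi_2\cW\times\Z$ of equal parity.

A point of $\cW_2$ determines a disc with $\cW$-structure. Applying the theory to its boundary gives a local system of categories on $\cW_2$, with fiber $\Rep(\cA)$. Hence we get a homomorphism
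\[
\Theta\colon\pi_2\cW_2\to\Aut(\id_{\Rep(\cA)}).
\]
A \emph{balancing} is a natural automorphism $\vartheta$ of the identity functor such that $\vartheta_{a\otimes b}$ is $\vartheta_a\otimes\vartheta_b$ times the double braiding.

\begin{lemma}\label{lem:Theta}
The homomorphism $\Theta$ has the following properties, for a suitable choice of generator of $\pi_2BSO(2)$.
\begin{enumerate}
\item[(a)] For $j\in\Inv$, the automorphism $\Theta(j,0)$ is the double braiding with $j^{\pm1}$.
\item[(b)] If $w$ is odd, then $\Theta(w,1)$ is a balancing.
\item[(c)] For every simple $a$, with dual $\bar a$, we have $\Theta(w,k)_a\,\Theta(w,-k)_{\bar a}=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The equivalence \eqref{eq:center} is natural in the object. So over $\cX$ our local system is $X\mapsto\End(\id_X)$, on which automorphisms of $X$ act by conjugation. The $2$-morphism $j\colon\id\Rightarrow\id$ then acts on $a$ by passing $j$ across $a$ on one side and back on the other. This is the double braiding.

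(b) Over a $2$-sphere representing $(w,1)$ the discs form a bundle of Euler number one. A disc with two holes induces a product on each fiber of the local system. The clutching function turns the two holes once around each other. The resulting discrepancy between $\Theta_{a\otimes b}$ and $\Theta_a\otimes\Theta_b$ is the double braiding or its inverse. We choose the generator so that it is the former.

(c) A representative of $(w,k)$ gives an oriented plane bundle $P$ over $S^2$, with a $\cW$-structure on $V=P\oplus\R$. On the unit sphere bundle of $V$, the sum of the vertical tangent bundle and the outward normal is the pullback of $V$. The fibers therefore form a family of spheres with $\cW$-structure.

Remove small discs around the two poles. The tangent planes there are $P$ and $P$ with the opposite orientation, and both carry the structure of $V$. So the two families of boundary circles represent $(w,k)$ and $(w,-k)$. We obtain a family of bilinear functors $\Rep(\cA)\times\Rep(\cA)\to\mathrm{Vect}$. Since the target is constant, the product of $\Theta(w,k)$ in the first variable and $\Theta(w,-k)$ in the second acts trivially on this functor.

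Over the base point, slide both holes into one hemisphere. This writes the surface as a pair of pants followed by a cap. The cap is adjoint to the disc that defines the unit. So the functor is $(a,b)\mapsto\Hom(1,a\otimes b)$, which is nonzero for $b=\bar a$.
\end{proof}

\subsection{The extension}
Let $BSO(3)\langle p_1\rangle$ be the homotopy fiber of $p_1\colon BSO(3)\to K(\Z,4)$.

\begin{proposition}\label{prop:p1}
The theory $Z_\cA$ extends to a local theory of oriented manifolds with $p_1$-structure, which assigns to the circle the ribbon category $\Rep(\cA)$.
\end{proposition}

\begin{proof}
Balancings form a torsor over the monoidal automorphisms of the identity functor. By [Q8], each such automorphism is the double braiding with a unique element of $\Inv$. Parts (a) and (b) of Lemma~\ref{lem:Theta} therefore give an odd $w$ with $\Theta(w,1)=\theta$.

We claim that $2w=0$. We have $2w\in\Inv$ and $(w,-1)=(2w,0)-(w,1)$. Part (c) of the lemma gives
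\[
1=\theta_a\,\theta_{\bar a}^{-1}\,\Theta(2w,0)_{\bar a}=\Theta(2w,0)_{\bar a}
\]
for every simple $a$. By part (a) the object $2w$ is transparent, and so it is trivial.

The space $BSO(3)$ is simply connected, with $H_2=\Z/2$, $H_3=0$, and $H_4=\Z$, and $p_1$ generates $H^4(BSO(3);\Z)$. So it has a cell structure with $3$-skeleton $S^2\cup_2e^3$. Since $2w=0$, the class $w$ extends to a based map from this skeleton to $\cW$. Its projection to $BSO(3)$ is homotopic to the inclusion, because $\pi_3BSO(3)=0$. We thus have a section of $\cW$ over the $3$-skeleton.

The homotopy groups of $\cX$ vanish above degree three. So the only remaining obstruction to a section lies in
\[
H^4(BSO(3);\pi_3\cX)=H^4(BSO(3);\Z)\otimes\C^\times .
\]
It is a multiple of $p_1$, and therefore vanishes on $BSO(3)\langle p_1\rangle$. We obtain a based lift $BSO(3)\langle p_1\rangle\to\cW$ that represents $w$ on the bottom cell. Pulling back the $\cW$-theory gives the extension. The Dehn twist, with the $p_1$-structure that extends over the disc, acts by $\Theta(w,1)=\theta$.
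\end{proof}

For each rational net we fix such an extension. By [Q5], its once-extended part is the Reshetikhin--Turaev theory of $\Rep(\cA)$ for some number $\kappa_\cA$ with $\kappa_\cA^6=p_+/p_-$.

\section{The framing anomaly}\label{sec:anomaly}

\subsection{Traces and rotation}
For a $1$-morphism $g\colon\cA\to\cA$, put $\cT(g):=\Hom(1,\Tr g)$. A $2$-morphism $y\colon g\Rightarrow g'$ induces a functor $\Tr(y)\colon\cT(g)\to\cT(g')$. The trace of $\id_\cA$ is the value of $Z_\cA$ on the circle with its rotation-invariant framing. Let $T$ be the automorphism of the identity functor of $\cT(\id_\cA)$ given by the full rotation, in the direction that defines $\theta$.

\begin{lemma}\label{lem:trace}
There is a sign $\epsilon$ with the following property. For every rational net $\cA$ there is an object $e_\cA\in\cT(\id_\cA)$ such that:
\begin{enumerate}
\item[(a)] for every $g$, the functor $y\mapsto\Tr(y)e_\cA$ is an equivalence $\Hom(\id_\cA,g)\to\cT(g)$;
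\item[(b)] for simple $a\in\Rep(\cA)$, the rotation $T$ acts on $\Tr(a)e_\cA$ by $\theta_at_\cA$, where $t_\cA:=\kappa_\cA^{\epsilon}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rotation-invariant circle and $S^1_b$ are obtained by closing the same arc $\coev$, with $\ev$ and with $\coev^R$ respectively. These two closing arcs are isomorphic as oriented bordisms with $p_1$-structure. The extension of $Z_\cA$ turns such an isomorphism into an equivalence
\[
\cT(g)\simeq\Hom\bigl(1,\coev^R\circ(g\otimes\id)\circ\coev\bigr)\simeq\Hom(\id_\cA,g),
\]
natural in $g$. Let $e_\cA$ correspond to the identity $2$-morphism of $\id_\cA$. Then (a) follows from naturality.

The full rotation is encoded by the circle bundle of Euler number one over $S^2$. Its vertical tangent bundle has two $p_1$-structures. One comes from the vertical framing and defines $T$. The other extends over the disc bundle and defines $\theta$. They differ by the relative Pontryagin number of the vertical tangent bundle of the disc bundle. This is the integral of the square of the Thom class, which is $\pm1$ and does not involve the net. By [Q5], a unit change of $p_1$-structure multiplies the theory by $\kappa_\cA^{\pm1}$. This proves (b).
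\end{proof}

Fix $\cA$ and $n\geq2$. Let $X:=\cA^{\otimes n}$, let $\sigma$ be the cyclic permutation of the factors, let $G:=\langle\sigma\rangle$, and let $Y:=X^G$. The nets $X$ and $Y$ are rational by [Q6].

\begin{lemma}\label{lem:product}
We have $t_X=t_\cA^n$.
\end{lemma}

\begin{proof}
By [Q4], $\Tr(\id_X)=\Tr(\id_\cA)^{\otimes n}$ with the diagonal circle action. Write $e_\cA^{\otimes n}\cong\Tr(\gamma)e_X$, with $\gamma\in\Rep(X)$ simple. Every simple $a\in\Rep(X)$ is an external product of simple objects. So $T$ acts on $\Tr(a)e_\cA^{\otimes n}\cong\Tr(a\otimes\gamma)e_X$ by $\theta_at_\cA^n$. All summands of $a\otimes\gamma$ thus have twist $\theta_at_\cA^n/t_X$, and Lemma~\ref{lem:twist} applies.
\end{proof}

\subsection{The orbifold defect}
Let $\varphi\colon X\to Y$ be the defect of the conformal embedding $Y\subset X$~\cite[\S1.C]{III}. It assigns $Y(I)$ to the intervals of one color, which we call the \emph{$Y$-side}, and $X(I)$ to all other bicolored intervals. For adjacent intervals $J$ and $K$ we have
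\begin{equation}\label{eq:add}
X(J\cup K)=Y(J)\vee X(K),
\end{equation}
because $X(J\cup K)$ is generated by $Y(J\cup K)$ and the charged unitaries in $X(K)$. The vacuum sector of $\varphi$ is $H_0(X)$. The defect is irreducible, and it is finite by the split property of $X$.

The group $G$ acts on $\varphi$ in $\CN_1$, covering the permutation action on $X$ and the trivial action on $Y$. By Proposition~\ref{prop:model}(a), this gives a functor $BG\times[1]\to\cC^\fin$. In particular it gives equivalences $s_g\colon\varphi g\Rightarrow\varphi$ for $g\in G$.

Let $\cF:=\End(\varphi)$. This is a semisimple rigid tensor category with simple unit. Writing whiskering as juxtaposition, define
\begin{align*}
\alpha&\colon\Rep(Y)\to\cF,& \alpha(b)&:=b\varphi,\\
\iota_g&\colon\Hom(\id_X,g)\to\cF,& \iota_g(x)&:=s_g\circ(\varphi x).
\end{align*}
An object $N\in\cF$ restricts to a $Y$-sector $N|_Y$. Recall from [Q6] that $H_0(X)|_Y$ is the sum of the invertible objects $\chi\in\widehat G$, which have trivial twist. The next lemma translates familiar properties of $\alpha$-induction into the present setting.

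\begin{lemma}\label{lem:alpha}
\begin{enumerate}
\item[(a)] We have $\alpha(b)|_Y\cong\bigoplus_\chi b\otimes\chi$ and $\iota_g(x)|_Y\cong x|_Y$. Moreover $\iota_1(a)$ is the $X$-sector $a$, regarded as a $\varphi$-$\varphi$-sector.
\item[(b)] Every simple object of $\cF$ is a summand of $\alpha(b)$ for some simple $b$.
\item[(c)] If $b$ is simple and centralizes $\widehat G$, then $\alpha(b)$ is a sum of objects $\iota_1(a)$ with $a$ simple and $\theta_a=\theta_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The whiskerings involve reparametrizations of the circle. These do not affect isomorphism classes, since diffeomorphisms are implemented by unitaries of $Y$, and we suppress them.

(a) The sector $\alpha(b)$ is the horizontal fusion of $b$ and $H_0(X)$ over $Y(I)$, where $I$ is the gluing interval. By the half-switch, its restriction to $Y$ is $b\otimes H_0(X)|_Y$. The sector $\varphi x$ is the fusion of $x$ and $H_0(X)$ over $X(I)$, which is $x$. Composing with $s_g$ twists an action of $X$ by an element of $G$, and this is invisible to $Y$.

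(b) Let $N\in\cF$ be simple. In $\alpha(N|_Y)=N\boxtimes_{Y(I)}H_0(X)$, the gluing interval lies on the $X$-side of $N$, so $X(I)$ acts on both factors. Since $Y(I)\subset X(I)$ has finite index, $L^2X(I)$ is a sub-bimodule of $L^2X(I)\boxtimes_{Y(I)}L^2X(I)$. This gives an embedding
\[
N\cong N\boxtimes_{X(I)}H_0(X)\hookrightarrow N\boxtimes_{Y(I)}H_0(X).
\]
It commutes with $Y$ on the free boundary of $N$, and with $X$ on the free boundary of $H_0(X)$. By \eqref{eq:add} it is a morphism of $\varphi$-$\varphi$-sectors. Now decompose $N|_Y$ into simple sectors.

(c) Let $N$ be a simple summand of $\alpha(b)$. By (a) and the hypothesis on $b$, the operator $e^{2\pi iL_0}$ acts on $N|_Y$ as the scalar $\theta_b$.

For an interval $J$ on the $Y$-side, $X(J)$ acts on $N$ in two ways. Indeed, $J$ can be enlarged to a bicolored interval through either the upper or the lower defect point. Write the full rotation as a product of diffeomorphisms with small supports. Their implementers lie in $Y$, and conjugation by them moves $X(J)$ once around the circle, through both defect points. By [Q6], the product of the implementers is a multiple of $e^{2\pi iL_0}$. Conjugation by $e^{2\pi iL_0}$ therefore carries one action of $X(J)$ to the other.

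Since this operator is a scalar, the two actions agree. So $N$ is an $X$-sector $a$. The nets $X$ and $Y$ have the same implementers, and hence $\theta_a=\theta_b$.
\end{proof}

For $y\in\cF$, the pair $(\varphi,y)$ is a morphism $(X,\id)\to(Y,\id)$ in the sense of [Q4]. By Lemma~\ref{lem:trace}(a), we may define an additive functor $\rho\colon\cF\to\Rep(Y)$ by
\[
\Tr(\varphi,y)\,e_X\cong\Tr(\rho(y))\,e_Y .
\]
Functoriality of the trace gives, for $b\in\Rep(Y)$ and $x\in\Hom(\id_X,g)$,
\begin{gather}
\rho(\alpha(b)\circ y)\cong b\otimes\rho(y),\label{eq:linear}\\
\Tr(\varphi,s_g)\Tr(x)\,e_X\cong\Tr(\rho(\iota_gx))\,e_Y.\label{eq:factor}
\end{gather}

\begin{lemma}\label{lem:rho}
If $y\ne0$, then $\rho(y)\neq0$. Every simple summand of $\rho(1)$ belongs to $\widehat G$, and $t_Y=t_X$.
\end{lemma}

\begin{proof}
Let $\varepsilon\colon\varphi\varphi^R\Rightarrow\id_Y$ be the counit. By the formula in [Q4], $\rho(y)=\varepsilon\circ\tilde y$, where $y\mapsto\tilde y$ is the composite of the equivalences
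\[
\cF\simeq\Hom(\id_X,\varphi^R\varphi)\simeq\cT(\varphi^R\varphi)\simeq\cT(\varphi\varphi^R)\simeq\Hom(\id_Y,\varphi\varphi^R).
\]
Taking $\tilde y$ adjoint to $\varepsilon$ shows that $\rho$ is not the zero functor. By Lemma~\ref{lem:alpha}(b) and \eqref{eq:linear}, it follows that $\rho(1)\neq0$. If $y\neq0$, choose $b$ such that the dual $\bar y$ is a summand of $\alpha(b)$. Then $1$ is a summand of $\alpha(b)\circ y$, so $\rho(1)$ is a summand of $b\otimes\rho(y)$. Hence $\rho(y)\ne0$.

By [Q4], the functor $\Tr(\varphi,s_1)$ commutes with $T$. So by \eqref{eq:factor} and Lemma~\ref{lem:trace}(b), all summands of $\rho(\iota_1a)$ have twist $\theta_at_X/t_Y$, for every simple $a\in\Rep(X)$.

Let $\gamma$ be a simple summand of $\rho(1)$, and let $\cD$ be the centralizer of $\widehat G$ in $\Rep(Y)$. For simple $b\in\cD$, the object $b\otimes\gamma$ is a summand of $\rho(\alpha(b))$. By Lemma~\ref{lem:alpha}(c), all its summands have twist $\theta_bt_X/t_Y$. Lemma~\ref{lem:twist} shows that $\gamma$ centralizes $\cD$ and that $\theta_\gamma=t_X/t_Y$. By the double centralizer theorem [Q8], $\gamma\in\widehat G$. In particular $\theta_\gamma=1$.
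\end{proof}

\subsection{Twisted sectors}
A sector from $\id_X$ to $\sigma$ carries actions of the algebras $\cA(I)^{\otimes n}$, whose factors are permuted cyclically on going around $S$. By the split property, this is the same as a sector of $\cA$ on the connected $n$-fold cover of $S$. Write $\pi_a\in\Hom(\id_X,\sigma)$ for the object corresponding to $a\in\Rep(\cA)$. These are the solitons of~\cite{LX,KLX}.

Let $a^{(1)}\in\Rep(X)$ be $a$ in the first factor and the vacuum in the others. Fusing with $a^{(1)}$ is fusing with $a$ along one lift of a half circle, so
\begin{equation}\label{eq:module}
\pi_\gamma\circ a^{(1)}\cong\pi_{a\otimes\gamma}.
\end{equation}

On the categorical side, $\Tr(\sigma)$ is the value of $Z_\cA$ on the mapping torus of a cyclic permutation of $n$ points. This mapping torus is the circle $\R/n\Z$, so we have an equivalence
\[
E\colon\cT(\id_\cA)\xrightarrow{\ \simeq\ }\cT(\sigma).
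\]
It is the case $f=\id$ of the equivalence $\Tr(f)\simeq\Tr(\sigma\circ(f\otimes\id\otimes\dots\otimes\id))$, which is natural in $f$. Hence $E$ intertwines $\Tr(a)$ with $\Tr(\sigma a^{(1)})$.

\begin{lemma}\label{lem:cover}
The functor $\Tr(\varphi,s_\sigma)\circ E\colon\cT(\id_\cA)\to\cT(\id_Y)$ intertwines $T$ with $T^n$.
\end{lemma}

\begin{proof}
Apply [Q4] to the functor $BG\times[1]\to\cC^\fin$. We obtain a functor $(LBG)_{hS^1}\times[1]\to\End_\cC(1)$, where $LBG$ is the free loop space. The component of $\sigma$ in $(LBG)_{hS^1}$ is the classifying space of the extension of $\R/\Z$ by $G$ determined by the generator $\sigma$. That extension is $\R/n\Z$. So $\Tr(\varphi,s_\sigma)$ is equivariant for actions of $\R/n\Z$ on its source and target.

The action of $G$ on $Y$ is trivial. So on the target, $\R/n\Z$ acts through $\R/\Z$, and its fundamental loop acts by $T^n$. By Proposition~\ref{prop:model}(a), the action of $G$ on $X$ is the image under $Z_\cA$ of the permutation action on $n$ points. By naturality in [Q4], the action on the source can be computed in the bordism category, where it is the rotation of the mapping torus. Its fundamental loop therefore corresponds to $T$ under $E$.
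\end{proof}

\begin{proposition}\label{prop:t}
For every $n\ge2$ we have $\bigl(t_\cA\,e^{2\pi ic/24}\bigr)^{n^2-1}=1$.
\end{proposition}

\begin{proof}
The object $E(e_\cA)$ is simple. So by Lemma~\ref{lem:trace}(a) it is $\Tr(\pi_\gamma)e_X$ for a simple $\gamma\in\Rep(\cA)$. For simple $a$, the interchange law and \eqref{eq:module} give
\[
E(\Tr(a)e_\cA)\cong\Tr(\sigma a^{(1)})\Tr(\pi_\gamma)e_X\cong\Tr(\pi_{a\otimes\gamma})e_X .
\]
Let $d$ be a simple summand of $a\otimes\gamma$, and let $N$ be a simple summand of $\iota_\sigma(\pi_d)$. By Lemma~\ref{lem:cover} and \eqref{eq:factor}, the automorphism $T^n$ acts on $\Tr(\rho(N))e_Y$ by $\theta_at_\cA$. This object is nonzero by Lemma~\ref{lem:rho}.

We compute the same scalar in a second way. By Lemma~\ref{lem:alpha}(b), $N$ is a summand of $\alpha(b)$ for a simple $b$. For $\chi\in\widehat G$, the double braiding of $b$ and $\chi$ is an $n$-th root of unity, so $\theta_{b\otimes\chi}^n=\theta_b^n$. By Lemma~\ref{lem:alpha}(a), some $b\otimes\chi$ occurs in $\pi_d|_Y$. So [Q7] gives
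\[
\theta_b^n=\theta_d\,e^{2\pi ic(n^2-1)/24}.
\]
By \eqref{eq:linear} and Lemma~\ref{lem:rho}, every simple summand of $\rho(N)$ also has the form $b\otimes\chi$. By Lemmas~\ref{lem:product} and~\ref{lem:rho}, $t_Y=t_\cA^n$. Hence $T^n$ acts on $\Tr(\rho(N))e_Y$ by $\theta_b^n\,t_\cA^{n^2}$.

Comparing the two computations gives
\[
\theta_d=\bigl(t_\cA\,e^{2\pi ic/24}\bigr)^{1-n^2}\,\theta_a
\]
for every simple $a$ and every simple summand $d$ of $a\otimes\gamma$. The result follows from Lemma~\ref{lem:twist}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:rotation}]
By Proposition~\ref{prop:t} for $n=2$ and $n=3$, the order of $t_\cA e^{2\pi ic/24}$ divides both $3$ and $8$. So $t_\cA=e^{-2\pi ic/24}$. By Lemma~\ref{lem:trace}, the functor $a\mapsto\Tr(a)e_\cA$ is an equivalence under which $T$ acts by $e^{2\pi i(h_a-c/24)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extended}]
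In view of Proposition~\ref{prop:p1} and [Q5], it remains to show that $\kappa_\cA=e^{2\pi ic/24}$. We know that $\kappa_\cA^\epsilon=e^{-2\pi ic/24}$, where $\epsilon$ does not depend on $\cA$. So one example determines $\epsilon$. The $SU(2)$ net at level one has $c=1$ and two invertible sectors, with twists $1$ and $i$. For this net $\kappa^6=(1+i)/(1-i)=i$, whereas $\kappa^{6\epsilon}=e^{-2\pi i/4}=-i$. Hence $\epsilon=-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
A framing determines a $p_1$-structure with the same relative Pontryagin number. The formula is therefore that of [Q5], with $\kappa=e^{2\pi ic/24}$ and $D=p_+\kappa^{-3}$. Finally, $\kappa^6=p_+/p_-$ gives $D^2=p_+p_-=\sum_ad_a^2$.
\end{proof}

\appendix
\section{Quoted results}\label{app}

\begin{description}
\item[Q1] \emph{The cobordism hypothesis}~\cite[Thms.~2.4.6 and 2.4.18, Rem.~4.2.4]{Lur}. Let $\cC$ be a symmetric monoidal $(\infty,3)$-category with duals. Framed local theories valued in $\cC$ are classified by its space of objects, which therefore carries an action of $O(3)$. For a space with a rank three vector bundle, theories with the corresponding tangential structure are classified by equivariant maps from the frame bundle to the space of objects. The generating loop of $SO(2)$ acts by the Serre automorphism.

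\item[Q2] \emph{Duals of nets}~\cite[Thms.~B and 2.17]{V}. The $3$-category of finite semisimple nets, finite semisimple defects, finite sectors, and intertwiners has all duals. An irreducible net is finite if it has finite index. A defect is finite if the algebras of disjoint intervals around the two defect points act on its vacuum sector through their spatial tensor product. The two-sided adjoint of a finite defect is obtained by exchanging the colors of bicolored intervals. The dual of $\cA$ is $\cA^{\mathrm{op}}$. On a genuinely bicolored interval, the evaluation and coevaluation defects are $\cA$ applied to a folded interval, made of two oppositely oriented copies of the part colored by the net, joined by an arc.

\item[Q3] \emph{Units}~\cite[\S4]{Hau}. In an $\infty$-category with finite limits, a quasi-unit for a non-unital category object $X_\bullet$ is a map $X_0\to X_1$ over $X_0\times X_0$ such that left and right composition with it are equivalent, over $X_0\times X_0$, to the identity. Forgetting units is an equivalence from category objects to the subcategory of non-unital category objects admitting a quasi-unit and maps preserving quasi-units.

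\item[Q4] \emph{Traces}~\cite[\S2]{HSS}. In a symmetric monoidal $(\infty,n)$-category, the trace is a symmetric monoidal functor on pairs $(X,f)$, where $X$ is dualizable and $f$ is an endomorphism of $X$. A morphism $(X,f)\to(Y,g)$ is a $1$-morphism $\varphi$ having a right adjoint, together with a $2$-morphism $y\colon\varphi f\Rightarrow g\varphi$. Its trace is
\[
\Tr(f)\to\Tr(\varphi^R\varphi f)\to\Tr(\varphi^Rg\varphi)\simeq\Tr(g\varphi\varphi^R)\to\Tr(g),
\]
given by the unit, $y$, cyclicity, and the counit. On pairs with $f$ invertible, the trace is invariant under the tautological circle action. All of this is natural in the ambient category.

\item[Q5] \emph{Once-extended theories}~\cite{BDSV}, \cite[Thms.~C and D]{Lim}. Consider a linear representation of the bordism bicategory of oriented $1$-, $2$-, and $3$-manifolds with $p_1$-structure, whose circle category has a simple unit. That category is modular, with braiding and twist given by the pair of pants and the Dehn twist. The representation is its Reshetikhin--Turaev theory for a sixth root $\kappa$ of $p_+/p_-$. A unit change of $p_1$-structure acts by $\kappa^{\pm1}$. With $D=p_+\kappa^{-3}$, the invariant of $\partial W_L$ with $p_1$-structure $f$ is $\kappa^{-p_1(W_L,f)}D^{-1-m}\langle L\rangle$, as in~\cite{BHMV}.

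\item[Q6] \emph{Rational nets}~\cite{KLM,LX,MTW,GL,DFK,Xu}. A rational net is split and strongly additive. Its sectors are direct sums of simple ones, and $\Rep(\cA)$ is a unitary modular category with twist $e^{2\pi iL_0}$. Diffeomorphisms supported in an interval are implemented by unitaries in the algebra of that interval. If the full rotation is written as a product of such diffeomorphisms, then the product of their implementers, normalized to be $1$ on the vacuum sector, acts as $e^{2\pi iL_0}$ on every sector. Tensor products of rational nets are rational, and their simple sectors are the external products. If a finite cyclic group $G$ acts faithfully on a rational net $X$, then $Y=X^G$ is rational and contains the implementers of $X$. Moreover $H_0(X)|_Y=\bigoplus_{\chi\in\widehat G}\chi$, and these summands form a copy of $\Rep(G)$ with trivial twist.

\item[Q7] \emph{Spins of twisted sectors}~\cite{LX}, \cite[\S6]{KLX}. Let $d\in\Rep(\cA)$ be simple. On $\pi_d|_Y$ the conformal Hamiltonian of $Y$ is $\frac1nL_0+\frac{c(n^2-1)}{24n}$, where $L_0$ is the Hamiltonian of $d$. So every simple summand $b$ of $\pi_d|_Y$ satisfies $\theta_b^n=\theta_d\,e^{2\pi ic(n^2-1)/24}$.

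\item[Q8] \emph{Modular categories}~\cite{Mug,GN}. In a modular category, $p_+p_-=\sum_ad_a^2$, and every fusion subcategory equals its double centralizer. The double braiding identifies the group of invertible objects with the group of monoidal automorphisms of the identity functor.
\end{description}

\end{document}
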